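\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\newcommand{\Wo}{\mathbf W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\aplim}{ap\,lim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Good measures for the $p$-Laplacian]{Good measures and reduced measures for the $p$-Laplacian with arbitrary absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D\subset\R^d$ be a bounded domain, $1<p\le d$, and let $g$ be any continuous
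non-decreasing function with $g(0)=0$. We determine all bounded measures $\mu$ on $D$
for which the Dirichlet problem for $-\Delta_pu+g(u)=\mu$ has a renormalized solution,
and we give a formula for the nearest such measure to an arbitrary one (the
\emph{reduced measure}). The answer is a one-dimensional integral test at
$\mu$-almost every point. The main tool is a nonlinear version of Doob's theorem on the
ratio of two potentials. We also treat the $p$-Laplace form of the problem of Brezis,
Marcus and Ponce on mollified data. Mollification selects the reduced measure when $g$
is doubling, but for $2<p<d$ it can fail to do so for the convex function $g(u)=e^u-1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\R^d$, $d\ge2$, be a bounded domain, let $1<p\le d$, let $\mu$ be a bounded
signed Borel measure on $D$, and assume that
\begin{enumerate}
\item[(H)] $g:\R\to\R$ is continuous and non-decreasing, and $g(0)=0$.
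\end{enumerate}
We study the problem
\begin{equation}\label{P}
-\Delta_pu+g(u)=\mu\quad\text{in }D,\qquad u=0\quad\text{on }\partial D,
\end{equation}
where $\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$ and solutions are
renormalized solutions in the sense of \cite{DMOP}. The measure $\mu$ is called
\emph{good} if \eqref{P} has a solution, and $\GG(g)$ is the set of good measures.

For $p=2$, B\'enilan and Brezis \cite{BB} found that not every measure is good. The good
measures were identified by Baras and Pierre \cite{BaP} for powers and by V\'azquez
\cite{V} for the exponential in the plane; see \cite{BLOP} for the exponential in higher
dimensions. Brezis, Marcus and Ponce \cite{BMP} introduced the \emph{reduced measure}
$\mu^*$, the largest good measure below $\mu$, and asked for descriptions of $\GG(g)$
and formulas for $\mu^*$. They also asked whether the solutions of
\begin{equation}\label{Pn}
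-\Delta_pu_n+g(u_n)=\rho_n*\mu\quad\text{in }D,\qquad u_n=0\quad\text{on }\partial D,
\end{equation}
where $\rho_n$ is a mollifier and $p=2$, converge to the solution with datum $\mu^*$.
They proved this for convex $g$. Klimsiak \cite{K} proved it for asymptotically convex
$g$. He also allowed $g$ to change sign, in which case $\mu^*$ is replaced by the metric
projection of $\mu$ onto $\GG(g)$.

These results rest on the linearity of the Laplacian, and much less is known for
$p\ne2$. Let $g(u)=|u|^{q-1}u$ with $q>p-1$, and put $s=q/(q+1-p)$. Bidaut-V\'eron,
Nguyen and V\'eron \cite{BNV} proved that $\mu$ is good if it does not charge sets of
zero Bessel capacity $C_{p,s}$. The necessary condition of Bidaut-V\'eron \cite{BV}
involves $C_{p,s+\eps}$ instead. For exponential $g$, the paper \cite{BNV} gives a
sufficient smallness condition with an unspecified constant.

Our main result is a necessary and sufficient condition, valid for every $p\in(1,d]$ and
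every $g$ satisfying (H). Let $\mu\ge0$, and let $U$ be a \emph{potential} of $\mu$,
that is, the lower semicontinuous representative of a solution of \eqref{P} with $g=0$.
Put
\begin{equation}\label{I}
R_U(x,s)=\dist\big(x,\R^d\setminus\{U>s\}\big),\qquad
I_U(x,t)=\int_1^\infty g(ts)\Big(\frac{R_U(x,s)}{s}\Big)^pds,
\end{equation}
\begin{equation}\label{Theta}
\Theta^g_\mu(x)=\sup\{t\ge0:\ I_U(x,t)<\infty\}\in[0,\infty].
\end{equation}
We prove that
\[
\mu\in\GG(g)\iff\Theta^g_\mu\ge1\quad\mu\text{-a.e.},
\]
and that for every $\mu\ge0$ the reduced measure exists and is given by
\[
\mu^*=\min\{1,\Theta^g_\mu\}^{p-1}\,\mu .
\]
For a signed measure the test applies to $\mu^+$ and $\mu^-$ separately, and the formula
gives the unique metric projection $\Pi_g(\mu)$ onto $\GG(g)$ (Theorems \ref{T1} and
\ref{T2}).

Suppose that $g$ satisfies the doubling condition
\begin{enumerate}
\item[($\Delta_2$)] $|g(2s)|\le C(1+|g(s)|)$ for all $s\in\R$.
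\end{enumerate}
Then the test can be written in terms of the numbers $\mu(B(x,r))$ alone. For powers it
shows that the condition of \cite{BNV} is also necessary (Example \ref{E1}). Without
($\Delta_2$) constants matter, and the test involves the potential itself. For instance,
if $g(u)=e^u-1$, then (Example \ref{E2})
\[
\Theta^g_\mu(x)=p\,\Big(\limsup_{r\to0}\frac{\inf_{B(x,r)}U}{\log(1/r)}\Big)^{-1}.
\]

We then return to \eqref{Pn}. Under ($\Delta_2$), every accumulation point of $(u_n)$
solves \eqref{P} with datum $\Pi_g(\mu)$ (Theorem \ref{T3}). On the other hand, for
$2<p<d$ and $g(u)=e^u-1$ there is a \emph{good} measure $\mu\ge0$ such that $(u_n)$ has an
accumulation point which does not solve \eqref{P} (Theorem \ref{T4}). So the theorems
of \cite{BMP,K} for convex $g$ do not extend to these values of $p$.

The difficulty is to compare a solution of \eqref{P} with $U$ near the singular set,
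with the exact constant and without superposition. We prove that if $-\Delta_pu=\nu$ and
$-\Delta_pU=\mu\ge0$, then
\[
\aplim_{y\to x}\frac{|u(y)|^{p-2}u(y)}{U(y)^{p-1}}=\frac{d\nu}{d\mu}(x)
\]
at $\mu$-almost every point where $U=\infty$ (Theorem \ref{ratio}). For $p=2$ this is a
form of Doob's fine limit theorem \cite[Chapter 1.XI]{Doob}. For $p\ne2$, the earlier
results known to us concern isolated singularities \cite{KV} and atoms \cite{LMQZ}. Our
proof combines an identity of Picone type (compare \cite{DS}), the estimates of
Kilpel\"ainen and Mal\'y \cite{KM2}, and a Carleson embedding. The passage from measures
with $g(U)\in L^1(D)$ to all good measures by an $L^1$-contraction follows the scheme of
\cite{K}. Uniqueness of solutions with concentrated data is neither used nor asserted.

\section{Notation and basic notions}

We write $\MM_b(D)$ for the bounded signed Borel measures on $D$, extended by zero,
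$\MM_b^+(D)$ for the positive ones, and $\|\mu\|=|\mu|(D)$. In the decomposition
$\mu=\mu_d+\mu_c$, the \emph{diffuse} part $\mu_d$ vanishes on sets of zero
$p$-capacity and the \emph{concentrated} part $\mu_c$ is carried by such a set. For
$\mu\ge0$ we put $\frac{d\nu}{d\mu}(x)=\lim_{r\to0}\nu(B(x,r))/\mu(B(x,r))$. This limit
exists $\mu$-a.e.\ and is the density of the absolutely continuous part of $\nu$. We write
$\aplim_{y\to x}f(y)=\ell$ if $\{|f-\ell|>\eps\}$ has Lebesgue density zero at $x$ for
every $\eps>0$.

Let $p'=p/(p-1)$, $T_k(s)=\max\{-k,\min\{s,k\}\}$ and $\tilde g(s)=-g(-s)$. Let
$\rho_n(x)=n^d\rho(nx)$, where $\rho$ is a smooth radial probability density that is
positive exactly on the open unit ball. For vectors or real numbers put
\[
A(\xi)=|\xi|^{p-2}\xi,\qquad E(\xi,\eta)=(A(\xi)-A(\eta))\cdot(\xi-\eta).
\]
Since $E>0$ off the diagonal, homogeneity and compactness give, for every $\kappa>0$,
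\begin{equation}\label{elem}
|\xi-\eta|+|A(\xi)-A(\eta)|^{1/(p-1)}\le\kappa|\eta|+C_\kappa E(\xi,\eta)^{1/p}.
\end{equation}

\subsection{Solutions and their approximation}

If $T_ku\in W^{1,p}_0(D)$ for all $k$, then $\nabla u$ is defined as $\nabla T_ku$ on
$\{|u|<k\}$, and $u$ is taken quasi-continuous.

\begin{definition}[\cite{DMOP}]
An a.e.\ finite function $u$ is a \emph{renormalized solution with datum}
$\mu\in\MM_b(D)$ if $T_ku\in W^{1,p}_0(D)$ for all $k>0$, $A(\nabla u)\in L^q(D)$ for
$q<d/(d-1)$, and
\[
-\Delta_pT_ku=\mathbf 1_{\{|u|<k\}}\mu_d+\lambda_k^+-\lambda_k^-
\]
on test functions in $W^{1,p}_0(D)\cap L^\infty(D)$. Here $\lambda_k^\pm\ge0$ are diffuse,
are carried by $\{u=\pm k\}$, and converge narrowly to $\mu_c^\pm$. We say that $u$
\emph{solves} \eqref{P} if $g(u)\in L^1(D)$ and $u$ is a renormalized solution with datum
$\mu-g(u)$.
\end{definition}

We call $u$ \emph{approximable with datum} $\nu$ if it is the a.e.\ limit of functions
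$u_n\in W^{1,p}_0(D)$ such that $\Delta_pu_n\in L^\infty(D)$,
$\sup_n\|\Delta_pu_n\|_{L^1}<\infty$, and $-\Delta_pu_n\to\nu$ in distributions.

\begin{proposition}\label{known}
\begin{enumerate}[\rm(i)]
\item Let $u_n\in W^{1,p}_0(D)$ and $\|\Delta_pu_n\|_{L^1}\le M$. Along a subsequence,
$u_n\to u$ and $\nabla u_n\to\nabla u$ a.e., and $A(\nabla u_n)\to A(\nabla u)$ in
$L^1(D)$. The limit is finite a.e., $T_ku\in W^{1,p}_0(D)$, and
$\int_D|\nabla T_ku|^p\le Mk$.
\item Let $h_n\to h$ weakly in $L^1(D)$, and let either $\mu_n=\mu$ or $\mu_n=\rho_n*\mu$.
Any sequence of renormalized solutions with data $\mu_n+h_n$ has a subsequence converging
a.e.\ to a renormalized solution with datum $\mu+h$. The same holds for subsequences.
\item Every renormalized solution is approximable with the same datum.
\item If $u,v\in W^{1,p}_0(D)$ solve \eqref{P} with bounded data $F,G$, then
$\int_D(g(u)-g(v))^+\le\int_D(F-G)^+$. If $F\le G$, then $u\le v$.
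\end{enumerate}
\end{proposition}

\begin{proof}
For (i) and (iv) see \cite{B6,DMOP}. Part (ii) is a case of the stability theorem
\cite[Theorem 3.4]{DMOP}. To apply it to $\rho_n*\mu$, write
$\mu_d=h_0-\operatorname{div}H$ with $h_0\in L^1$ and $H\in L^{p'}$ in a ball containing
$\overline D$, and mollify each term.

For (iii), note that $|\langle\Delta_pT_ku,\phi\rangle|\le M\|\phi\|_\infty$ with $M$
independent of $k\in\mathbb N$. By the Hahn--Banach theorem, $\Delta_pT_ku$ lies in the
$W^{-1,p'}$-closure of $\{F\in L^\infty(D):\|F\|_{L^1}\le M\}$. Since $\Delta_p^{-1}$ is
continuous, there are $u_k$ with $\Delta_pu_k$ in this set and
$\|u_k-T_ku\|_{W^{1,p}_0}\le2^{-k}$. Now use (i).
\end{proof}

\subsection{Superharmonic functions and potentials}

Fix $\gamma$ with $p-1<\gamma<d(p-1)/(d-1)$. Let $w$ be $p$-superharmonic with Riesz
measure $\omega=-\Delta_pw$, and put
\[
m_w(x,r)=\inf_{B(x,r)}w,\qquad
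\Wo_r^R\omega(x)=\int_r^R\Big(\frac{\omega(B(x,t))}{t^{d-p}}\Big)^{1/(p-1)}\frac{dt}t .
\]
Suppose that $w\ge0$ in $B(x,2r)$, and let $B=B(x,r)$ and $\delta=m_w(x,r)$. The weak
Harnack and Caccioppoli inequalities \cite{HKM,MZ} give, for every $L>0$,
\begin{equation}\label{WH}
\fint_B\big(w^\gamma+r^\gamma|\nabla w|^\gamma\big)\le C\delta^\gamma,\qquad
r^p\fint_B|\nabla T_Lw|^p\le CL\delta^{p-1},\qquad
\omega(B)\le Cr^{d-p}\delta^{p-1}.
\end{equation}
Every non-negative weak subsolution $v$ in $B$, for example $v=(\tau-w)^+$ with $\tau$
constant, satisfies
\begin{equation}\label{sup}
\sup_{B(x,r/2)}v\le C\Big(\fint_Bv^\gamma\Big)^{1/\gamma}.
\end{equation}
If $w\ge0$ in $B(x,3R)$, then by \cite[Theorem 1.6]{KM2}
\begin{equation}\label{KM}
c\,\Wo_0^R\omega(x)\le w(x)\le C\big(m_w(x,R)+\Wo_0^{2R}\omega(x)\big).
\end{equation}
If $w\ge0$ in $B(x,4R)$ and $0<r\le R$, then also
\begin{equation}\label{KMinf}
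c\,\Wo_r^R\omega(x)\le m_w(x,r)\le C\big(m_w(x,R)+\Wo_r^{4R}\omega(x)\big).
\end{equation}
For the lower bound, apply the last inequality in \eqref{WH} to $w-m_w(x,2t)$ on $B(x,t)$
and integrate in $dt/t$. For the upper bound, the Hardy--Littlewood maximal theorem gives
$y\in B(x,r)$ with $\omega(B(y,t))\le C(t/r)^d\omega(B(x,2r))$ for $t\le r$. Apply
\eqref{KM} at $y$, and use \eqref{WH} to get $m_w(y,R)\le Cm_w(x,R)$.

A sequence of non-negative $p$-superharmonic functions in a domain, whose infima over one
ball are bounded, has a subsequence converging a.e.\ to a $p$-superharmonic function. The
Riesz measures then converge vaguely \cite{KM1,TW}.

A renormalized solution with datum $\mu\ge0$ has a non-negative $p$-superharmonic
representative $U$ \cite{DMOP}, which we call a \emph{potential} of $\mu$. By
\cite[Theorem 2.1]{PV},
\begin{equation}\label{glob}
U\le C\,\Wo_0^{2\operatorname{diam}D}\mu\quad\text{in }D.
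\end{equation}
The set $\{U=\infty\}$ has zero $p$-capacity \cite{HKM} and carries $\mu_c$
\cite[Lemma 2.9]{KKT}. The function $R_U(\cdot,s)$ in \eqref{I} is $1$-Lipschitz. It tends
to zero uniformly as $s\to\infty$, because $|\{U>s\}|\to0$. If $U(x)<\infty$, then
$R_U(x,s)=0$ for large $s$. Hence $\Theta^g_\mu=\infty$ $\mu_d$-a.e.

\section{Preparatory results}

\begin{lemma}\label{energy}
Let $u$ be approximable with datum $\nu$, and let $U$ be a potential of
$\mu\in\MM_b^+(D)$. There is a $p$-superharmonic function $W\ge\max\{1,|u|,U\}$, with
finite Riesz measure $\omega\ge\mu$, such that
\[
\int_D\frac1W\,E\Big(\nabla v,\frac vW\nabla W\Big)<\infty
\qquad\text{for }v=u\text{ and }v=U.
\]
\end{lemma}

\begin{proof}
Let $u_n,U_n$ be approximating sequences. Define $W_n\in1+W^{1,p}_0(D)$ by
$-\Delta_pW_n=|\Delta_pu_n|+|\Delta_pU_n|$. By comparison,
$W_n\ge1+\max\{|u_n|,|U_n|\}$. Put $z_n=u_n/W_n$. Then
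$W_n\nabla z_n=\nabla u_n-z_n\nabla W_n$ and $A(z_n\nabla W_n)=A(z_n)A(\nabla W_n)$, so
\[
\int_D\frac{E(\nabla u_n,z_n\nabla W_n)}{W_n}
=\int_DA(\nabla u_n)\cdot\nabla z_n-\frac1p\int_DA(\nabla W_n)\cdot\nabla|z_n|^p
\le\|\Delta_pu_n\|_{L^1}.
\]
Here we used $|z_n|\le1$ and $-\Delta_pW_n\ge0$. The same holds for $U_n$. Let $W$ be the
$p$-superharmonic representative of a subsequential limit of $(W_n)$, and apply
Proposition \ref{known}(i) and Fatou's lemma.
\end{proof}

The next result is the nonlinear ratio limit theorem.

\begin{theorem}\label{ratio}
Let $u$ be approximable with datum $\nu$, and let $U$ be a potential of
$\mu\in\MM_b^+(D)$. Then
\[
\aplim_{y\to x}\frac{u(y)}{U(y)}=A^{-1}\Big(\frac{d\nu}{d\mu}(x)\Big)
\qquad\text{for }\mu_c\text{-a.e. }x.
\]
\end{theorem}

\begin{proof}
Take $W$ and $\omega$ from Lemma \ref{energy}, and put $z=u/W$, so that $|z|\le1$. We show
that
\begin{equation}\label{core}
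\aplim_{y\to x}z(y)=A^{-1}\Big(\frac{d\nu}{d\omega}(x)\Big)
\qquad\text{for }\omega\text{-a.e. }x\text{ with }W(x)=\infty .
\end{equation}
The same proof applies to $U/W$. Since $\mu\le\omega$, $d\mu/d\omega>0$ $\mu$-a.e., and
$W=\infty$ $\mu_c$-a.e., the theorem follows by division.

Define $h\ge0$ by $Wh^p=E(\nabla u,z\nabla W)$ in $D$, and $h=0$ outside $D$. Then
$h\in L^p(\R^d)$, and \eqref{elem} gives
\begin{equation}\label{pt}
W|\nabla z|+|A(\nabla u)-A(z)A(\nabla W)|^{1/(p-1)}
\le\kappa|\nabla W|+C_\kappa W^{1/p}h .
\end{equation}
Fix $q$ with $\max\{1,p-1\}<q<p$, so close to $p$ that
$\frac{q(p-1)}{p(q-p+1)}\le\gamma$.

\emph{Step 1. Sums over scales.} Let $r_j=2^{-j}$, $B_j=B(x,r_j)$ and
\[
h_j(x)=\Big(\fint_{B_j}h^q\Big)^{1/q},\qquad
M_j(x)=\sup_{t\ge r_j}t^{1-d}\omega(B(x,t)).
\]
If $x\in B(y,R)$ and $r_j\le R$, then $M_j(x)\ge(2R)^{1-d}\omega(B(y,R))$. Therefore
\[
\sum_{j:\,r_j\le R}\int_{B(y,R)}\frac{r_j}{M_j}\,d\omega\le(2R)^d .
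\]
This is Carleson's condition. The Carleson embedding theorem \cite[Chapter II]{S}, applied
to $h^q\in L^{p/q}$, gives $\sum_j\int r_jh_j^pM_j^{-1}d\omega\le C\int h^p<\infty$.

From now on we fix $x\in\operatorname{supp}\omega\cap D$ such that $W(x)=\infty$,
$\frac{d\nu}{d\omega}(x)$ exists and is finite, and $\sum_jr_jh_j^p/M_j<\infty$.
Constants may depend on $x$. Sums start at an index $j_0$ with $B_{j_0-3}\subset D$.
Choose radially non-increasing $\psi_j\in C_c^\infty(B_j)$, equal to $1$ on $B_{j+1}$,
with $|\nabla\psi_j|\le C/r_j$. Put $m_j=m_W(x,r_j)$, so that $m_j\uparrow\infty$, and
\[
\alpha_j=\Big(r_j^{p-d}\int\psi_j\,d\omega\Big)^{1/(p-1)},\qquad
b_j=m_j-m_{j-1}+r_jM_j^{1/(p-1)},\qquad e_j=m_j^{1/p}r_jh_j .
\]
By \eqref{WH} applied to $W-m_{j-1}$, we have
$(r_j^{p-d}\omega(B_j))^{1/(p-1)}\le C(m_j-m_{j-1})$. Hence $\alpha_j\le Cb_j$ and
\[
r_jM_j^{1/(p-1)}\le Cr_j+C\sum_{i\le j}2^{i-j}(m_i-m_{i-1}).
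\]
Summing in $j$, and using \eqref{KMinf} for the first inequality below, we get
\begin{equation}\label{sums}
c\,m_J\le\sum_{j\le J}\alpha_j\le C\sum_{j\le J}b_j\le Cm_J .
\end{equation}
Moreover $\sum_je_j^p/(m_jb_j^{p-1})\le\sum_jr_jh_j^p/M_j<\infty$. By Kronecker's lemma,
$\sum_{j\le J}e_j^p/b_j^{p-1}=o(m_J)$. H\"older's inequality and \eqref{sums} then yield
\begin{equation}\label{small}
\sum_{j\le J}e_j=o(m_J).
\end{equation}

\emph{Step 2. Estimates at one scale.} Let $c_j$ be a median of $z$ on $B_j$, and let
$\ell_j=\int\psi_j\,d\nu\big/\int\psi_j\,d\omega$. We claim that for every $\eps>0$ there
is $C_\eps$ such that, with $\lambda_j=\eps b_j+C_\eps e_j$,
\begin{gather}
\big|B_j\cap\{m_j|z-c_j|>\lambda_j\}\big|\le\eps|B_j|,\label{osc}\\
\alpha_j\,|\ell_j-A(c_j)|^{1/(p-1)}\le\lambda_j .\label{flux}
\end{gather}

For $K>1$ put $\chi=\big(1-(W-m_{j-1})/(Kb_j)\big)^+$ on $B_j$. By \eqref{WH},
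\[
|B_j\cap\{\chi<\tfrac12\}|\le CK^{-\gamma}|B_j|,\qquad
r_j\fint_{B_j}|\nabla\chi|\le CK^{-1/p'},\qquad
r_j\fint_{B_j}\chi|\nabla W|\le CK^{1/p}b_j .
\]
Each of the functions $\phi_\pm=\chi\min\{m_j(z-c_j)^\pm/\lambda_j,1\}$ belongs to
$W^{1,p}(B_j)$ and vanishes on at least half of $B_j$. Since $W\ge m_j$ on $B_j$,
Poincar\'e's inequality and \eqref{pt} give
\[
\fint_{B_j}\phi_\pm\le CK^{-1/p'}+C\,\frac{\kappa K^{1/p}b_j+C_\kappa e_j}{\lambda_j}.
\]
Choose $K$ large, then $\kappa$ small, then $C_\eps$ large. This proves \eqref{osc}.

Next, test the equations for $u$ and $W$ with $\psi_j$:
\begin{align*}
r_j^{d-p}\alpha_j^{p-1}\big(\ell_j-A(c_j)\big)
={}&\int\big(A(\nabla u)-A(z)A(\nabla W)\big)\cdot\nabla\psi_j\\
&+\int\big(A(z)-A(c_j)\big)A(\nabla W)\cdot\nabla\psi_j .
\end{align*}
By \eqref{WH} and the choice of $q$, we have
$\fint_{B_j}(W^{1/p}h)^{p-1}\le C(m_j^{1/p}h_j)^{p-1}$. So by \eqref{pt} the first
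integral is at most $Cr_j^{d-p}(\kappa b_j+C_\kappa e_j)^{p-1}$ in absolute value. By
H\"older's inequality the second is at most $Cr_j^{d-p}b_j^{p-1}\Xi_j$, where
\[
\Xi_j=\Big(\fint_{B_j}|A(z)-A(c_j)|^{\gamma/(\gamma-p+1)}\Big)^{(\gamma-p+1)/\gamma}\le2 .
\]
Since $b_j\le Cm_j$, estimate \eqref{osc} with a smaller value of $\eps$ shows that
$\Xi_j$ is as small as we wish whenever $e_j/b_j$ is below a suitable threshold. If
$e_j/b_j$ is above that threshold, then $b_j\le C_\eps e_j$. In both cases \eqref{flux}
follows.

\emph{Step 3. Conclusion.} If $\eps<2^{-d-1}$, then \eqref{osc} implies
$m_j|c_{j+1}-c_j|\le\lambda_j$. As $\eps$ is arbitrary, \eqref{sums} and \eqref{small}
give
\[
\sum_{j\le J}\alpha_j|c_J-c_j|\le\sum_{i<J}|c_{i+1}-c_i|\sum_{j\le i}\alpha_j
\le C\sum_{i<J}m_i|c_{i+1}-c_i|=o(m_J).
\]
Define $\ell$ by $A(\ell)=\frac{d\nu}{d\omega}(x)$. Since $\psi_j$ is radially
non-increasing, $\ell_j\to A(\ell)$. Hence \eqref{flux}, \eqref{sums} and \eqref{small}
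give
\[
\sum_{j\le J}\alpha_j|A(\ell)-A(c_j)|^{1/(p-1)}=o(m_J).
\]
But $\sum_{j\le J}\alpha_j\ge c\,m_J$. So there are indices $j(J)\le J$ for which both
$c_J-c_{j(J)}$ and $A(\ell)-A(c_{j(J)})$ tend to zero. Thus $c_J\to\ell$. Finally
$b_J\le Cm_J$ and $e_J=o(m_J)$, so \eqref{osc} gives \eqref{core}.
\end{proof}

\begin{lemma}\label{scale}
Let $\mu,\lambda\in\MM_b^+(D)$, and compute $\Theta^g_\mu$ and $\Theta^g_\lambda$ from any
potentials $U$ of $\mu$ and $V$ of $\lambda$. Then
\[
\Theta^g_\mu=\Big(\frac{d\lambda}{d\mu}\Big)^{1/(p-1)}\Theta^g_\lambda
\qquad\mu\text{-a.e. on }\Big\{\frac{d\lambda}{d\mu}>0\Big\}.
\]
In particular, up to a $\mu$-null set, $\Theta^g_\mu$ does not depend on the choice of $U$.
\end{lemma}

\begin{proof}
Both sides are infinite $\mu_d$-a.e.\ on this set. By Theorem \ref{ratio} it remains to
consider a point $x$ at which $V/U$ has the approximate limit
$\ell=(d\lambda/d\mu)^{1/(p-1)}\in(0,\infty)$. Let $0<t<t'<\ell$. As $s\to\infty$, the
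proportion of $B(x,R_U(x,s))$ on which $V\le t's$ tends to zero. Applying \eqref{sup} to
$(t's-V)^+$, we get $R_V(x,ts)\ge\frac12R_U(x,s)$ for large $s$. Hence
$I_V(x,\tau)<\infty$ implies $I_U(x,t\tau)<\infty$, and so
$\Theta^g_\mu(x)\ge\ell\,\Theta^g_\lambda(x)$. Exchanging $U$ and $V$ gives the reverse
inequality.
\end{proof}

\begin{proposition}\label{nec}
Let $\mu\in\MM_b(D)$. Suppose that $g(u)\in L^1(D)$ and that $u$ is approximable with datum
$\mu-g(u)$. Then $\Theta^g_{\mu^+}\ge1$ $\mu^+$-a.e.\ and
$\Theta^{\tilde g}_{\mu^-}\ge1$ $\mu^-$-a.e.
\end{proposition}

\begin{proof}
The second assertion is the first one for $-u$ and $\tilde g$. Let $U$ be a potential of
$\mu^+$, and let $0<t<1$. The measures $\mu^-$ and $g(u)\,dx$ are singular with respect to
$\mu_c^+$. So by Theorem \ref{ratio}, $u/U$ has approximate limit $1$ at
$\mu_c^+$-a.e.\ point. Hence $\mu_c^+$ is carried by the union over $a>0$ of the compact
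sets $K_a$ of points $x\in D$ such that $\dist(x,\partial D)\ge10a$ and
\[
|B(x,r)\cap\{u\le tU\}|\le\tfrac14|B(x,r)|\qquad\text{for all }r\le a .
\]
Fix $a$, and choose $s_0\ge1$ so that $R_U(\cdot,s)\le a$ for $s\ge s_0$.

Let $s\ge s_0$, $x\in K_a$ and $R=R_U(x,s)>0$. Then $U>s$ in $B(x,R)$, and $U\le s$ at some
point of its boundary. By \eqref{WH}, $\mu^+(B(x,5R))\le Cs^{p-1}R^{d-p}$. Also by
\eqref{WH}, there is $\Lambda=\Lambda(d,p)$ such that $U\le\Lambda s$ on three quarters of
$B(x,R)$. So the set
\[
F_s=\{s<U\le\Lambda s,\ u>tU\}
\]
fills at least half of $B(x,R)$. By Vitali's lemma there are disjoint balls $B(x_i,R_i)$ of
this kind whose fivefold enlargements cover $K_a\cap\{U>s\}$. On $B(x_i,5R_i)$ we have
$R_U(\cdot,s)\le6R_i$. Therefore
\[
\int_{K_a}R_U(x,s)^p\,\mu^+(dx)\le Cs^{p-1}\sum_iR_i^d\le Cs^{p-1}|F_s| .
\]
Since $g(ts)\le g(u)$ on $F_s$, it follows that
\[
\int_{K_a}\int_{s_0}^\infty g(ts)\Big(\frac{R_U(x,s)}s\Big)^pds\,\mu^+(dx)
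\le C\int_{s_0}^\infty\int_{F_s}g(u)\,dx\,\frac{ds}s\le C\log\Lambda\int_D|g(u)| .
\]
Thus $\Theta^g_{\mu^+}\ge t$ $\mu_c^+$-a.e. Let $t\uparrow1$, and recall that
$\Theta^g_{\mu^+}=\infty$ $\mu_d^+$-a.e.
\end{proof}

For the converse we need an estimate of level sets in the opposite direction, with an
arbitrarily small change of level.

\begin{lemma}\label{level}
Let $V$ be a potential of a compactly supported $\lambda\in\MM_b^+(D)$, and let $\eps>0$.
Then for all large $s$,
\[
|\{V>(1+\eps)s\}|\le C_\eps\,s^{1-p}\int R_V(x,s)^p\,\lambda(dx).
\]
\end{lemma}

\begin{proof}
By \eqref{glob}, $\{V>s\}$ lies in a fixed compact subset of $D$ for large $s$. Also
$R_V(\cdot,s)\to0$ uniformly. By the weak type inequality for the maximal function, it is
therefore enough to find $\eta=\eta(d,p,\eps)>0$ with the following property. If $V\ge0$ is
$p$-superharmonic with Riesz measure $\lambda$ in a domain containing
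$B(y,R_V(y,s)/\eta)$, and $V(y)>(1+\eps)s$, then
\[
\sup_{r>0}\,r^{-d}\int_{B(y,r)}R_V(x,s)^p\,\lambda(dx)\ge\eta\,s^{p-1}.
\]
Suppose that no such $\eta$ exists. After translation and scaling we obtain
$p$-superharmonic $V_n\ge0$ in domains containing $B(0,n)$, with Riesz measures
$\lambda_n$ and $R_n=R_{V_n}(\cdot,1)$, such that
\begin{equation}\label{contra}
V_n(0)>1+\eps,\qquad R_n(0)=1,\qquad
\int_{B(0,r)}R_n^p\,d\lambda_n\le\frac{r^d}n\quad(r>0).
\end{equation}
There are points $x_n$ with $|x_n|=1$ and $V_n(x_n)\le1$. Along a subsequence,
$x_n\to x_\infty$, and $V_n$ converges a.e.\ to a $p$-superharmonic function
$V_\infty\ge0$ on $\R^d$ with Riesz measure $\lambda_\infty=\lim\lambda_n$.

Suppose that $V_\infty(x)>1$. By lower semicontinuity and \eqref{sup}, there is $r>0$ such
that $V_n>1$ on $B(x,2r)$ for large $n$. Then $R_n\ge r$ on $B(x,r)$, and \eqref{contra}
gives $\lambda_n(B(x,r))\to0$. This shows that $V_\infty(x_\infty)\le1$ and that
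$\lambda_\infty(\{V_\infty>1\})=0$.

For such $x$, apply \eqref{KM} with $2R=\dist(x,\{V_\infty\le1\})$. The Wolff term
vanishes, and the infimum is at most $C$ by \eqref{WH}. Hence $V_\infty$ is bounded, and so
it belongs to $W^{1,p}_{\rm loc}(\R^d)$. Test its equation with
$\phi\,T_\kappa((V_\infty-1)^+)/\kappa$, where $0\le\phi\in C_c^\infty$, and let
$\kappa\downarrow0$. We find that $(V_\infty-1)^+$ is a subsolution. Put
$m=\inf V_\infty\le1$. By \eqref{sup} and \eqref{WH},
\[
\sup_{B(0,r/2)}(V_\infty-1)^+\le C\Big(\fint_{B(0,r)}(V_\infty-m)^\gamma\Big)^{1/\gamma}
\le C\big(m_{V_\infty}(0,r)-m\big)\longrightarrow0\qquad(r\to\infty).
\]
Thus $V_\infty\le1$.

Finally, $V_n-1>0$ in $B(0,1)$, so \eqref{KM} gives
\[
V_n(0)-1\le C\big(m_{V_n}(0,\tfrac14)-1+\Wo_0^{1/2}\lambda_n(0)\big).
\]
We have $m_{V_n}(0,\frac14)\to1$ because $V_\infty\le1$. The Wolff term tends to zero
because $\lambda_n(B(0,r))\le2^pr^d/n$ for $r\le\frac12$. This contradicts \eqref{contra}.
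\end{proof}

For $\lambda\in\MM_b^+(D)$ let $V_n[\lambda]\in W^{1,p}_0(D)$ be the solution of
$-\Delta_pV=\rho_n*\lambda$.

\begin{proposition}\label{suff}
Let $\mu\in\MM_b^+(D)$ satisfy $\Theta^g_\mu\ge1$ $\mu$-a.e. Given $\eps>0$ and a sequence
of indices $n\to\infty$, there is a compactly supported measure $\lambda$ with
$0\le\lambda\le\mu$ and $\|\mu-\lambda\|<\eps$, such that along a subsequence
$V_n[\lambda]$ converges a.e.\ to a potential $V$ of $\lambda$ with $g(V)\in L^1(D)$.
\end{proposition}

\begin{proof}
By Proposition \ref{known}(ii) we may assume that $V_n[\mu]$ converges a.e.\ to a potential
$U$ of $\mu$. Let $0<t<1$. Then $I_U(\cdot,t)<\infty$ $\mu$-a.e. Choose a compact set
$K\subset D$ on which $I_U(\cdot,t)$ is bounded and such that $\mu(D\setminus K)<\eps/2$.
Along a further subsequence, $V_n[\mathbf 1_K\mu]$ converges a.e.\ to a potential $V_0$ of
$\mathbf 1_K\mu$. By comparison $V_0\le U$, and so $R_{V_0}\le R_U$.

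For $v>0$ we have $g(t^3v)\log(1/t)\le\int_{t^2v}^{tv}g(ts)\,ds/s$. By Lemma \ref{level}
with $1+\eps$ replaced by $1/t$, we get for large $s_0$
\[
\int_Dg(t^3V_0)\le C+C\int_{s_0}^\infty g(ts)\,|\{V_0>s/t\}|\,\frac{ds}s
\le C+C\int_KI_U(x,t)\,\mu(dx)<\infty .
\]
Take $\lambda=t^{3(p-1)}\mathbf 1_K\mu$ and $V=t^3V_0$, with $t$ close enough to $1$.
\end{proof}

\section{Main results}

\begin{theorem}\label{T1}
Let $1<p\le d$ and let $g$ satisfy {\rm(H)}. A measure $\mu\in\MM_b(D)$ is good if and only
if
\[
\Theta^g_{\mu^+}\ge1\quad\mu^+\text{-a.e.}\qquad\text{and}\qquad
\Theta^{\tilde g}_{\mu^-}\ge1\quad\mu^-\text{-a.e.}
\]
\end{theorem}

\begin{proof}
Necessity follows from Propositions \ref{known}(iii) and \ref{nec}. For sufficiency, put
$g_k=T_k\circ g$, and let $u_{k,n}$ solve \eqref{Pn} with $g_k$ in place of $g$. By
Proposition \ref{known}(i),(ii) and a diagonal argument, along one sequence of indices $n$
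we have $u_{k,n}\to u_k$ a.e.\ for every $k$, where $u_k$ is a renormalized solution with
datum $\mu-g_k(u_k)$.

Let $\eps>0$, and apply Proposition \ref{suff} to $\mu^+$ and this sequence. Since
$-\Delta_pV_n[\lambda]+g_k(V_n[\lambda])\ge\rho_n*\lambda$, Proposition \ref{known}(iv)
gives
\begin{equation}\label{kato}
\int_D\big(g_k(u_{k,n})-g_k(V_n[\lambda])\big)^+\le\|(\mu-\lambda)^+\|<\eps .
\end{equation}
Letting $n\to\infty$, we obtain $\int_D(g_k(u_k)-g(V))^+\le\eps$ for all $k$, where
$g(V)\in L^1(D)$. So the positive parts of $g_k(u_k)$ are uniformly integrable. The same
argument with $\mu^-$ and $\tilde g$ treats the negative parts. By the Dunford--Pettis
theorem and Proposition \ref{known}(ii), a subsequence of $(u_k)$ converges a.e.\ to a
renormalized solution $u$ with datum $\mu-h$, where $h$ is the weak limit of $g_k(u_k)$.
By Vitali's theorem $h=g(u)$.
\end{proof}

For $\mu\in\MM_b(D)$ define
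\[
\Pi_g(\mu)=\min\{1,\Theta^g_{\mu^+}\}^{p-1}\mu^+
-\min\{1,\Theta^{\tilde g}_{\mu^-}\}^{p-1}\mu^- .
\]

\begin{theorem}\label{T2}
The measure $\Pi_g(\mu)$ is good, and $\|\mu-\Pi_g(\mu)\|<\|\mu-\nu\|$ for every other good
measure $\nu$. If $\mu\ge0$, then $\Pi_g(\mu)$ is the largest good measure below $\mu$.
\end{theorem}

\begin{proof}
Write $\Theta=\Theta^g_{\mu^+}$ and $\lambda=\min\{1,\Theta\}^{p-1}\mu^+$. By Lemma
\ref{scale}, $\Theta^g_\lambda=\Theta/\min\{1,\Theta\}\ge1$ $\lambda$-a.e. The negative
part is treated in the same way, so $\Pi_g(\mu)$ is good by Theorem \ref{T1}.

Let $\nu$ be good. Theorem \ref{T1} and Lemma \ref{scale} give
\begin{equation}\label{dens}
\frac{d\nu}{d|\mu|}\le\frac{d\nu^+}{d\mu^+}\le\Theta^{p-1}\qquad\mu^+\text{-a.e.},
\end{equation}
and there is a symmetric lower bound $\mu^-$-a.e. The unique point of
$(-\infty,\Theta^{p-1}]$ nearest to $1$ is $\min\{1,\Theta\}^{p-1}$. Hence
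$\|\mu-\nu\|\ge\|\mu-\Pi_g(\mu)\|$. Equality forces $\nu$ to be absolutely continuous with
respect to $|\mu|$, with the same density as $\Pi_g(\mu)$. The last assertion also follows
from \eqref{dens}.
\end{proof}

In the examples we take $\mu\ge0$ and use the following form of \eqref{I}, which comes from
Fubini's theorem:
\begin{equation}\label{Ifub}
I_U(x,t)=p\int_0^{\dist(x,\partial D)}\hat g_t\big(m_U(x,r)\big)\,r^{p-1}\,dr,\qquad
\hat g_t(\tau)=\int_1^{\max\{1,\tau\}}\frac{g(ts)}{s^p}\,ds .
\end{equation}

\begin{example}\label{E1}
Assume ($\Delta_2$). Then $\Theta^g_\mu$ takes only the values $0$ and $\infty$. By
\eqref{KMinf} and \eqref{Ifub}, $\mu^*$ is the restriction of $\mu$ to the set of $x$ such
that
\[
\int_0^1\hat g_1\big(\Wo_r^1\mu(x)\big)\,r^{p-1}\,dr<\infty .
\]
Let $g(u)=|u|^{q-1}u$ with $q>p-1$, and put $s=q/(q+1-p)$. By the discrete Hardy
inequality on dyadic radii, the condition becomes
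\[
\int_0^1\Big(\frac{\mu(B(x,r))}{r^{d-ps}}\Big)^{1/(s-1)}\frac{dr}r<\infty .
\]
This Wolff potential is finite $\mu$-a.e.\ exactly when $\mu$ does not charge sets of zero
$C_{p,s}$-capacity \cite[Sections 4.5 and 6.3]{AH}. So this capacity condition
characterizes the good measures.
\end{example}

\begin{example}\label{E2}
Let $g(u)=\exp(u^a)-1$ for $u\ge0$, where $a>0$. Then
$\log\hat g_t(\tau)\sim(t\tau)^a$ as $\tau\to\infty$. Put
\[
\mathcal L(x)=\limsup_{r\to0}\frac{m_U(x,r)}{(\log(1/r))^{1/a}} .
\]
If $(t\mathcal L(x))^a<p$, the integral \eqref{Ifub} converges. If
$(t\mathcal L(x))^a>p$, then $r^p\hat g_t(m_U(x,r))$ is unbounded as $r\to0$, and the
integral diverges because $m_U(x,\cdot)$ is non-increasing. Hence
$\Theta^g_\mu=p^{1/a}/\mathcal L$. In particular, $\mu$ is good if and only if
$\mathcal L\le p^{1/a}$ $\mu$-a.e.
\end{example}

We now turn to mollified data.

\begin{theorem}\label{T3}
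Assume {\rm(H)} and {\rm($\Delta_2$)}. Let $\mu\in\MM_b(D)$, and let $u_n$ solve
\eqref{Pn}. Every subsequence of $(u_n)$ has a further subsequence converging a.e.\ to a
solution of \eqref{P} with datum $\Pi_g(\mu)$.
\end{theorem}

\begin{proof}
Put $\pi=\Pi_g(\mu)$, and let $v_n$ solve \eqref{Pn} with datum $\rho_n*\pi$. Take
$\lambda$ and $V$ from Proposition \ref{suff} applied to $\pi^+$. We have
$(\rho_n*\lambda)(B(x,r))\le\lambda(B(x,2r))$ for $r\ge1/n$, and
$(\rho_n*\lambda)(B(x,r))\le C(nr)^d\lambda(B(x,2/n))$ for $r\le1/n$. Since $\lambda$ has
compact support, \eqref{glob} and \eqref{KM} give $V_n[\lambda]\le C(1+V)$ for all $n$. By
($\Delta_2$), $g(C(1+V))\in L^1(D)$. Arguing as in \eqref{kato}, and in the same way for
$\pi^-$, we see that $(g(v_n))$ is uniformly integrable.

Recall that $\|g(u_n)\|_{L^1}\le\|\mu\|$. By Proposition \ref{known} we can pass to a
subsequence along which $u_n\to u$ and $v_n\to v$ a.e., together with their gradients,
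where $v$ solves \eqref{P} with datum $\pi$. We may also assume that $g(u_n)-g(u)$
converges vaguely to some $\tau\in\MM_b(D)$. Then $u$ is approximable with datum
$\mu-\tau-g(u)$. By Proposition \ref{nec} and Theorem \ref{T1}, $\mu-\tau$ is good. So by
Theorem \ref{T2},
\[
\|\tau\|\ge\|\mu-\pi\| .
\]

Let $S_n=\{|u_n-v_n|\ge1,\ |g(u_n)-g(u)|>1\}$, so that $|S_n|\to0$. By ($\Delta_2$), the
functions $\mathbf 1_{D\setminus S_n}(g(u_n)-g(u))$ are uniformly integrable, and hence
tend to zero in $L^1(D)$. Therefore
$\|\tau\|\le\liminf_n\int_{S_n}|g(u_n)-g(v_n)|$. Testing the difference of the two
equations with $T_1(u_n-v_n)$ gives
\[
\int_{\{|u_n-v_n|<1\}}E(\nabla u_n,\nabla v_n)+\int_{S_n}|g(u_n)-g(v_n)|
\le\|\mu-\pi\|\le\|\tau\| .
\]
By Fatou's lemma, $\nabla u=\nabla v$ a.e.\ on $\{|u-v|<1\}$. Let $\chi\in C_c^\infty(\R)$
with $\chi(0)=1$. The function $T_1(u-v)\chi(v/k)$ belongs to $W^{1,p}_0(D)$. Its gradient
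is $T_1(u-v)\nabla\chi(v/k)$, which has $L^p$ norm $O(k^{-1/p'})$. Letting $k\to\infty$ in
Poincar\'e's inequality, we get $u=v$.
\end{proof}

Convexity of $g$ cannot replace ($\Delta_2$) in this theorem.

\begin{theorem}\label{T4}
Let $2<p<d$ and $g(u)=e^u-1$. There are a good measure $\mu\in\MM_b^+(D)$ and indices
$n_j\to\infty$ such that no subsequence of the solutions $u_{n_j}$ of \eqref{Pn} converges
a.e.\ to a solution of \eqref{P}.
\end{theorem}

\begin{proof}
\emph{Step 1. Mollification raises the potential of a sphere.} Put $\beta=(d-p)/(p-1)$.
For a compactly supported radial measure $\pi\ge0$, the radial solution of
$-\Delta_pP=\pi$ in $\R^d$ that vanishes at infinity is
\[
P[\pi](y)=\int_{|y|}^\infty\Big(\frac{\pi(B(0,r))}{|S^{d-1}|\,r^{d-1}}\Big)^{1/(p-1)}dr .
\]
Let $\sigma$ be the uniform measure on the unit sphere, with total mass $c_0$ chosen so
that $P[\sigma](y)=p\min\{1,|y|^{-\beta}\}$. Put $H(t)=\int_{\{y_1<t\}}\rho$. Then
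$(\rho_n*\sigma)(B(0,1+t/n))\to c_0H(t)$, and so
\[
n\big(P[\rho_n*\sigma](0)-p\big)\longrightarrow
p\beta\Big(\int_{-1}^1H^{1/(p-1)}\,dt-1\Big).
\]
The limit is positive, because $\int_{-1}^1H=1$, $0<H<1$ on $(-1,1)$, and $p>2$. Hence we
can fix $n_0$, $K>2$ and $\tau>0$ such that the solution $P_K$ of
$-\Delta_pP_K=\rho_{n_0}*\sigma$ in $W^{1,p}_0(B(0,K))$ satisfies $P_K(0)>p+2\tau$.

\emph{Step 2. The measure.} We construct families of $N_j$ spheres of radius $r_j$,
starting from one small sphere well inside $D$ for $j=0$. Write $L_j=\log(1/r_j)$. On each
sphere of generation $j$ choose $k_j$ points at mutual distances at least
$d_j=c\,r_jk_j^{-1/(d-1)}$, arranged so that they become equidistributed as
$k_j\to\infty$. These points are the centres of generation $j+1$. Put $N_{j+1}=k_jN_j$, and
define the radius as the small solution of
\[
1/N_{j+1}=c_0\,r_{j+1}^{d-p}L_{j+1}^{p-1}.
\]
Since $d-p<d-1$, we can take $k_j\ge j$ so large that $r_{j+1}\le2^{-j-4}d_j$ and
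$L_{j+1}\ge2^jL_j$. The uniform probability measures on the successive generations converge
to a probability measure $\mu$ with compact support in $D$. Each sphere of generation $j$
carries mass $1/N_j$ of $\mu$ within distance $2r_{j+1}$ of it.

Let $j\ge1$ and $r_{j+1}\le r\le r_j$. Counting centres gives, for every $x$,
$\mu(B(x,r))\le CN_j^{-1}(r/r_j)^{d-1}+CN_{j+1}^{-1}$. Equivalently,
\begin{equation}\label{cantor}
\Big(\frac{\mu(B(x,r))}{r^{d-p}}\Big)^{1/(p-1)}
\le CL_j\frac r{r_j}+CL_{j+1}\Big(\frac{r_{j+1}}r\Big)^\beta .
\end{equation}
Moreover, if $x_j$ is any centre of generation $j$, then
\begin{equation}\label{blow}
r_j^{p-d}L_j^{1-p}\,\mu(x_j+r_j\,\cdot\,)\longrightarrow\sigma
\quad\text{vaguely in }\R^d .
\end{equation}

\emph{Step 3. The measure is good.} Let $U$ be a potential of $\mu$, and let
$x\in\operatorname{supp}\mu$. Let $x_j$ be the centre of the sphere of generation $j$ next
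to $x$, and put $U_j(y)=U(x_j+r_jy)/L_j$. By \eqref{KMinf} and \eqref{cantor},
$m_{U_j}(0,R)\le CR^{-\beta}+o(1)$ for each $R\ge1$. By \eqref{blow}, every subsequential
limit of $(U_j)$ is $p$-superharmonic in $\R^d$ with Riesz measure $\sigma$. By \eqref{WH}
and \eqref{KM} it is bounded and tends to zero at infinity. By comparison it equals
$P[\sigma]$.

Fix $0<\eta<1/8$. The convergence just proved, together with \eqref{sup} for the lower
bound, gives
\[
(p-C\eta-o(1))L_j\le m_U(x,4\eta r_j)\le m_U(x,\eta r_j)\le(p+o(1))L_j .
\]
Apply \eqref{KMinf} to $U-m_U(x,4\eta r_j)$ with $R=\eta r_j$, and use \eqref{cantor}. For
$r_{j+1}/\eta\le r\le\eta r_j$ we get
\[
m_U(x,r)\le(p+C\eta+o(1))L_j+CL_{j+1}\Big(\frac{r_{j+1}}r\Big)^\beta
\le(p+C\eta+C\eta^\beta+o(1))\log\frac1r .
\]
In the last step we used that $r^\beta\log(1/r)$ increases for small $r$. For
$\eta r_j\le r\le r_j/\eta$ we have
$m_U(x,r)\le m_U(x,\eta r_j)\le(p+o(1))\log(1/r)$. As $\eta$ is arbitrary,
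$\limsup_{r\to0}m_U(x,r)/\log(1/r)\le p$. By Example \ref{E2}, $\mu$ is good.

\emph{Step 4. Loss of mass.} Put $n_j=\lceil n_0/r_j\rceil$. Suppose that, along a
subsequence, $u_{n_j}$ converges a.e.\ to a solution $u$ of \eqref{P}. By Proposition
\ref{known}(i), $g(u_{n_j})\to g(u)$ in distributions. These functions are non-negative and
converge a.e., so they converge in $L^1_{\rm loc}(D)$. For large $j$, the $N_j$ balls of
radius $Kr_j$ about the centres of generation $j$ are disjoint and lie in a fixed compact
subset of $D$. Their total volume tends to zero. Hence for some centre $x_j$,
\begin{equation}\label{loss}
\int_{B(x_j,Kr_j)}g(u_{n_j})=o(1/N_j)=o\big(r_j^{d-p}L_j^{p-1}\big).
\end{equation}
Put $w_j(y)=u_{n_j}(x_j+r_jy)/L_j\ge0$. By \eqref{blow} and \eqref{loss},
$-\Delta_pw_j\to\rho_{n_0}*\sigma$ in $L^1(B(0,K))$. By comparison, $w_j$ is at least the
solution in $B(0,K)$ with the same right-hand side and zero boundary values. These
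solutions converge in measure to $P_K$, by stability for $L^1$ data \cite{B6}. So
$u_{n_j}\ge(p+\tau)L_j$ on a subset of $B(x_j,Kr_j)$ of measure at least $c\,r_j^d$. The
integral in \eqref{loss} is then at least $c\,r_j^{d-p-\tau}$, a contradiction.
\end{proof}

\end{document}
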